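\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[defi]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sec}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
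\DeclareMathOperator{\mon}{mon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Deciding Rogers--Ramanujan type identities]{A decision procedure for Rogers--Ramanujan type partition identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is decidable whether two regularly linked sets of partitions, in particular two linked partition ideals, are equinumerous, and whether such a set satisfies a given Rogers--Ramanujan type identity. This follows from a zero test for special values of entire solutions of linear $q$-difference systems with polynomial coefficients, which we obtain by letting the modular group act on the systems.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Rogers--Ramanujan type identities}
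For a set $\cC$ of partitions, let $f_\cC(x,q)=\sum_{\lambda\in\cC}x^{\ell(\lambda)}q^{|\lambda|}$, where $\ell(\lambda)$ is the number of parts and $|\lambda|$ is their sum. Two sets $\cC,\cD$ are \emph{equinumerous} if $f_\cC(1,q)=f_\cD(1,q)$. A \emph{Rogers--Ramanujan type} (\emph{RR type}) identity is a formula
\begin{equation}\label{eq:RR}
f_\cC(1,q)=\prod_{a=1}^{N}(q^a;q^N)_\infty^{-e_a}\qquad(e_a\in\Z),
\end{equation}
where $(x;q)_\infty=\prod_{j\ge0}(1-xq^j)$ and $\cC$ is defined by difference conditions.

Andrews \cite{And} proposed to study such identities for a whole class of sets at once, the \emph{linked partition ideals}. In their proof of Nandi's conjectures, Takigiku and Tsuchioka \cite{TT} enlarged this class to the \emph{regularly linked sets}. Here the multiplicity vector of a partition is cut into blocks of a fixed length $s$, and the blocks are required to lie in a finite alphabet. The resulting word must avoid a regular language of factors and a regular language of prefixes. We need only the following property.

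\begin{theo}[{\cite[\S3.3]{TT}}]\label{theo:TT}
Given a regularly linked set $\cC$, one can compute a matrix $A$ over $\Z[x,q]$ and the initial value $F(0)$ of a solution of $F(x)=A(x)F(q^sx)$ that has $f_\cC(x,q)$ as an entry.
\end{theo}

\subsection{Algorithmic proofs of identities}
The usual proof of \eqref{eq:RR} has three steps: find a $q$-difference equation, solve it, and evaluate the solution at $x=1$. Theorem \ref{theo:TT} automates the first step. The other two have depended on finding a suitable $q$-hypergeometric formula in each case.

The difficulty is that \eqref{eq:RR} has no free parameter. The WZ method \cite{WZ} applies after one has guessed a version with a parameter, as in \cite{Pau,Sil}. The valence formula applies after one has shown that the left-hand side is modular. For instance, the modulo 9 identities conjectured by Kanade and Russell \cite{KR} in 2015 were proved only in 2026 \cite{Miz,Xia}.

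The closest earlier work is by Bartholdi \cite{Bar}. He reduces an identity between two finite automata to the integrality of one holonomic series, and he describes searches for certificates of this integrality. A false identity is always detected, but the searches need not succeed for a true one.

\subsection{Main results}
The aim of this paper is to give a method that always succeeds.

\begin{theo}\label{theo:partition}
There are algorithms that decide
\begin{enumerate}
\item whether two given regularly linked sets are equinumerous, and
\item whether a given regularly linked set satisfies a given identity \eqref{eq:RR}.
\end{enumerate}
In particular, both problems are decidable for linked partition ideals.
\end{theo}

Put $\K=\Q(q)$. Let $A$ be a square matrix over $\K[x]$, and let $F$ be a column vector over $\K[[x]]$ with
\begin{equation}\label{eq:F}
F(x)=A(x)F(qx).
\end{equation}
Then $F$ is specified by finitely many of its coefficients. The $q$-order of the coefficient of $x^i$ grows quadratically with $i$, so $F(1)$ is defined over $\Q((q))$. Let $\cR$ be the set of all series $vF(1)$, where $v$ is a row vector over $\K$. Direct sums and tensor products show that $\cR$ is a $\K$-algebra.

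\begin{theo}\label{theo:main}
There is an algorithm that decides whether a given element of $\cR$ is zero.
\end{theo}

Nothing is assumed about the system \eqref{eq:F}. It need not be hypergeometric, and its values need not be modular. The substitution $x\mapsto x^s$ in Theorem \ref{theo:TT} gives $f_\cC(1,q)\in\cR$, and likewise $(q^a;q^N)_\infty\in\cR$. Hence Theorem \ref{theo:main} implies Theorem \ref{theo:partition}. Running the algorithm on the finitely many inputs of a given length, we also obtain an analogue of Sturm's bound.

\begin{coro}
There is a computable function $N(\cdot)$ such that an identity as in Theorem \ref{theo:partition}, with description of length $s$, is true as soon as it holds modulo $q^{N(s)}$.
\end{coro}

The algorithm contains an exhaustive search. We give no estimate of its running time and do not claim that it is practical.

\subsection{Families of systems and the modular group}
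We show that a true identity belongs to an algebraic family of identities that is stable under a modular transformation, and that such a family can be verified from finitely many coefficients. The proof has four parts.

\begin{enumerate}
\item An identity is an algebraic condition on the monodromy of a $q$-difference system. The monodromy is a vector bundle with two flags on the elliptic curve $\C^\times/q^\Z$.
\item A system with $q=e^{2\pi i\sigma}$ has a \emph{modular transform}, which is a system with $q=e^{2\pi i\gamma\sigma}$ and the same monodromy. It depends holomorphically on $\sigma$ across the real axis, and it has exponential type at the cusp $\gamma^{-1}\infty$.
\item The exponential type implies that an identity persists on the Zariski closure of the transformed systems. Iterating, we reach a family whose dimension no longer grows. The integrality of $q$-expansions then shows that this family is cut out by algebraic equations in the monodromy.
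\item If these equations held exactly to a large finite order $N$, their errors would have size $|q|^N$. This is incompatible with holomorphy across the real axis.
\end{enumerate}

The description of the monodromy in (1) goes back to Birkhoff; see \cite{Sau,RSZ}, and see \cite{BP} for the form with two filtrations, which was proposed by Kontsevich and Soibelman. The construction in (2) is a version of the monodromization of Buslaev and Fedotov \cite{BF}. Continuation across the real axis is also the theme of \cite{GW,GRW}. We prove the statements we need, since we use them in families and with uniform bounds. The auxiliary polynomials in (3) follow the algebraization method of the Chudnovskys, Andr\'e and Bost \cite{Bos}, which was applied to integral $q$-expansions in \cite{CDT}.

\subsection*{Organization of the paper}
In \S\ref{sect:systems} we encode an identity by a system and introduce coordinates. In \S\ref{sect:growth} we estimate integral $q$-series on algebraic varieties. In \S\ref{sect:modular} we construct the modular transform, and in \S\ref{sect:alg} we construct the algebraic families. In \S\ref{sect:proof} we prove Theorem \ref{theo:main}. Appendix \ref{sect:appe} lists the standard facts (A1)--(A4) that we use, and proves two lemmas on sectors.

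Throughout, $\e(w)=e^{2\pi iw}$ and $G^+(x)=G(qx)$. The letter $C$ denotes positive constants that may change from line to line. If $q$ is a function on a scheme $Z$, then $Z^<$ is the set of complex points with $0<|q|<1$.

\section{$q$-difference systems and their monodromy}\label{sect:systems}

\subsection{Slopes}
Let $S$ be a commutative $\Q$-algebra and $q\in S^\times$. Let $\mu=(\mu_1\le\dots\le\mu_n)$ be integers, and put $d_l=\mu_1+\dots+\mu_l$. We call $l$ a \emph{break} if $l=n$ or $\mu_l<\mu_{l+1}$.

\begin{defi}
A matrix $A\in\GL_n(S((x)))$ \emph{has slopes} $\mu$ if $x^{-d_l}\bigwedge^lA$ is regular at $x=0$ for every $l$, and its value at $0$ has invertible trace $c_l$ for every break $l$.
\end{defi}

\begin{lemm}\label{lemm:normal}
Let $S$ be local, let $A$ have slopes $\mu$, and let $\kappa_1<\kappa_2<\cdots$ be the distinct slopes.
\begin{enumerate}
\item There is $G\in\GL_n(S[[x]])$ with $G^{-1}AG^+=\bigoplus_jx^{\kappa_j}U_j$, where each $U_j$ is invertible over $S[[x]]$.
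\item Let $S$ be $\C$ or $\C[\epsilon]/(\epsilon^2)$, let $0<|q|<1$, and let $A$ be convergent. Then there is a convergent $G$ with $G^{-1}AG^+=x^\mu U$, where $U$ is block upper triangular and $U(0)$ is invertible. For each break $l$, its first $l$ columns have the same formal span as in \textup{(1)}.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $B=x^{-\mu_1}A$ and let $l$ be the first break. Then $\bigwedge^{l+1}B(0)=0$, and $\bigwedge^lB(0)$ has invertible trace. After a constant change of basis, $B=(B_{ij})_{i,j=1,2}$, where $B_{11}(0)$ is invertible of size $l$ and the other blocks vanish at $0$. Solve
\begin{equation}\label{eq:riccati}
\begin{aligned}
Q&=(B_{21}+B_{22}Q^+)U_1^{-1},&U_1&=B_{11}+B_{12}Q^+,\\
P^+&=U_1^{-1}(PB'-B_{12}),&B'&=B_{22}-QB_{12}
\end{aligned}
\end{equation}
by $x$-adic iteration. The matrix $\left(\begin{smallmatrix}I&0\\Q&I\end{smallmatrix}\right)$ makes $B$ triangular, and $\left(\begin{smallmatrix}I&P\\0&I\end{smallmatrix}\right)$ then turns it into $U_1\oplus B'$. Exterior powers show that $x^{\mu_1}B'$ has the remaining slopes, so (1) follows by induction. For (2) we omit $P$. The equation for $Q$ is a contraction on a small disc because $|q|<1$.
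\end{proof}

The eigenvalues of the $U_j(0)$ are the \emph{exponents}. We call $A$ \emph{non-resonant} if no two exponents of the same block have quotient $q^i$ with $i\in\Z\setminus\{0\}$.

\begin{defi}
Fix slopes $\mu,\nu$ and an integer $m\ge3$. A \emph{system} over $S$ consists of $q\in S^\times$, a root $\zeta\in S$ of the $m$th cyclotomic polynomial, matrices $g,A\in\GL_n(S[x^{\pm1}])$, and \emph{frames} $V_1,\dots,V_{m-1}\in\GL_n(S)$. We require that $A$ has slopes $\mu$, and that $g(x)^{-1}A(x/q)^{-1}g(x/q)$ has slopes $\nu$ in the variable $1/x$.
\end{defi}

The matrix $g$ glues a vector bundle on $\PP^1$, in which a section $\psi$ is regular at $\infty$ if $g^{-1}\psi$ is. The second condition concerns the equation $\psi=A\psi^+$ written in this frame at $\infty$. The matrix $V_i$ trivializes the fiber at the \emph{marked point} $\zeta^i$. An isomorphism of systems is an isomorphism of bundles that respects the equation and the frames. A system is \emph{non-resonant} if it is so at both $0$ and $\infty$. We often treat only $0$, since $x\mapsto1/x$ exchanges the two ends.

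For a complex system with $0<|q|<1$, Lemma \ref{lemm:normal}(2) gives subspaces $\cF^0_l(x)$ and $\cF^\infty_l(x)$ of dimension $l$, indexed by the breaks. The equation extends them to all $x\in\C^\times$. They are determined by growth. Indeed, suppose that $\psi$ solves $\psi=A\psi^+$ on $q^\Z x$, and that $l$ is the least break with $\psi(x)\in\cF^0_l(x)$, where $\psi(x)\neq0$. Then the triangular form gives
\begin{equation}\label{eq:growth}
\log|\psi(q^ix)|=\tfrac12\mu_l\,i^2\log|1/q|+O(i)\qquad(i\to+\infty).
\end{equation}

\subsection{Encoding an identity}

\begin{prop}\label{prop:encode}
Given $f\in\cR$, one can compute $\mu,\nu$ with $\mu_1<\mu_2$, a break $l$ of $\nu$, and $s\ge1$ with the following property. For every $m\ge3$ one can compute a non-resonant system over $\overline\K$ whose specializations with small $|q|\neq0$ satisfy
\begin{equation}\label{eq:incidence}
\cF^0_1(\zeta)\subseteq\cF^\infty_l(\zeta)
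\end{equation}
if and only if $f(q^s)=0$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $f=vF(1)$, with $F$ as in \eqref{eq:F}. Write $F=F_0+x^NG$ with $\deg F_0<N$, where $N$ is so large that $A'=q^NA=\sum_jA_jx^j$ vanishes at $q=0$. Then $G=r+A'G^+$ for a polynomial vector $r=\sum_jr_jx^j$. The row vector $h(t)=\sum_{i\ge0}t^i\,vA'(1)\cdots A'(q^{i-1})$ satisfies
\[
h(t)=v+t\sum_jh(q^jt)A_j,\qquad f=vF_0(1)+\sum_jh(q^j)r_j.
\]
Put $\Pi(t)=\prod_{i\ge0}\det(I-q^itA_0)$, so that $\Pi(1)=1+O(q)$. For large $J$, the entries of
\[
\Pi(t)\,\bigl(1,h(t),h(qt),\dots,h(q^Jt)\bigr)
\]
satisfy a system \eqref{eq:F} whose constant term has exactly one nonzero eigenvalue, counted with multiplicity. A $\K$-linear combination of these entries has the value $\Pi(1)f$ at $t=1$. Adding a multiple of $(1-t)\Pi(t)$, we get $\varphi=\sum_ia_it^i$ with $a_0\ne0$ and $\varphi(1)=\Pi(1)f$.

Let $\mathsf S$ be the shift $t\mapsto qt$. In the formal module generated by the entries, the entries span a lattice stable under $\mathsf S^{-1}$. On its reduction modulo $t$, the operator $\mathsf S^{-1}$ has at most one nonzero eigenvalue. So the slope $0$ occurs at most once. By (A1), $\varphi$ is killed by an operator $\sum_{i,j\ge0}p_{ij}t^i\mathsf S^j$ whose terms with $i=0$ involve exactly two consecutive powers of $\mathsf S$. Such an operator can be found by search. Indeed, the image of $\varphi$ under a given operator satisfies a computable $q$-difference equation, so finitely many coefficients decide whether it is zero.

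\emph{Step 2.} Let $2\kappa$ be an even integer larger than the order of this operator. Put $p=q^{2\kappa}$ and $B(y)=\sum_ia_iq^{\kappa i^2}y^i$. Then $B$ is killed by the operator in which $t^i$ is replaced by $q^{\kappa i^2}y^i\mathsf S^{2\kappa i}$. Its lowest power of $\mathsf S$ has a constant coefficient, and its highest power has a monomial coefficient. So the companion system for $\vec B=(B(y),B(qy),\dots)$ is polynomial in $y$ and invertible over $\K[y^{\pm1}]$. Its constant term has exactly one nonzero eigenvalue.

Iterate this system to get step $p$, and adjoin the equation $\chi(y)=B(y)+q^\kappa y\chi(py)$. The enlarged system has the same three properties. Hence its least slope at $0$ is $0$, with multiplicity one. It has the solutions $(\vec B,\chi_\pm)$, where
\[
\chi_+(y)=\sum_{i\ge0}q^{\kappa i^2}y^iB(p^iy),\qquad
\chi_-(y)=-\sum_{i<0}q^{\kappa i^2}y^iB(p^iy).
\]
The first solution is holomorphic at $0$, so it spans $\cF^0_1$.

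Fix a small $q\neq0$. We have $|a_i|\le C^{i+1}|q|^{\delta i^2}$ for some $\delta>0$. Hence $B(p^{-i})$ and $\chi_-(p^{-i})$ are $O(C^i|p|^{-\vartheta i^2/2})$ as $i\to+\infty$, where $\vartheta=\kappa/(\kappa+\delta)<1$. On the other hand,
\[
(\chi_+-\chi_-)(p^{-i})=q^{-\kappa i^2}\varphi(1)\sum_{j\in\Z}q^{\kappa j^2}.
\]
By \eqref{eq:growth}, applied after the ramification below, $\cF^0_1(1)$ lies in the part of the flag at $\infty$ with slopes $<1$ if and only if $\varphi(1)=0$.

\emph{Step 3.} Replace $q$ by $q^s$ and put $y=(x/\zeta)^{2\kappa s}$, with $s$ chosen so that all slopes become integers. By (A1) there are lattices at $0$ and $\infty$ in which the equation has these slopes and is non-resonant. They define a vector bundle on $\PP^1$, and we choose any frames. The resulting change of basis over $\overline\K[x^{\pm1}]$ can be found by search. Non-resonance is decidable because the $q$-orders of the exponents leave only finitely many possible quotients $q^i$.
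\end{proof}

\subsection{The monodromy map}
From now on we fix $\mu$ and $\nu$, and we put
\[
k=2+\max_i\{|\mu_i|,|\nu_i|\},\qquad m=4n^2k^2+2.
\]
Let $0<|q|<1$. The local holomorphic solutions of $\psi=A\psi^+$ form a vector bundle $\cE$ on $\C^\times/q^\Z$, and the $\cF^0_l$ and $\cF^\infty_l$ are subbundles. By (A1), each flag can be refined to one whose quotients are line bundles, of degrees $\mu_i$ or $\nu_i$ respectively.

Let $\cE(k)$ be the sheaf of solutions with poles of order $\le k$ on $q^\Z$. It is generated by its sections and has $H^1=0$. The space $\mathsf H=H^0(\cE(k))$ has dimension $\deg\cE(k)\le2nk$. The evaluation $\psi\mapsto(V_i\psi(\zeta^i))_i$ embeds $\mathsf H$ in $\C^{n(m-1)}$.

\begin{defi}
The \emph{monodromy} $\mon(p)$ of a system $p$ consists of the modular invariant $j(q)$, the subspace $\mathsf H\subset\C^{n(m-1)}$, and all the subspaces $V_i\cF^0_l(\zeta^i)$ and $V_i\cF^\infty_l(\zeta^i)$. By the Pl\"ucker and Segre embeddings, we regard it as a point of a projective space.
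\end{defi}

Thus \eqref{eq:incidence} says that $\mon(p)$ lies in an explicit algebraic set $\mathcal I$ defined over $\Q$.

\begin{lemm}\label{lemm:immersion}
Let $p$ be non-resonant, with $0<|q|<1$ and $j'(q)\ne0$. A first order deformation of $p$ with constant monodromy is trivial.
\end{lemm}

\begin{proof}
The number $q$ is not deformed. Let $A_\epsilon$ be the deformed matrix. Lift a basis $(\psi_a)$ of $\mathsf H$ to solutions $\psi_a+\epsilon\dot\psi_a$ whose framed values at the marked points are constant. Let $\mathcal N$ be the kernel of $\mathsf H\otimes\mathcal O\to\cE(k)$. Then $(c_a)\mapsto\sum_ac_a\dot\psi_a$ is a section of $\Hom(\mathcal N,\cE(k))$ that vanishes at the $m-1$ marked points. This bundle is generated by its sections and has degree $(\dim\mathsf H)^2<m-1$. So the section is zero.

Hence there is a holomorphic $W=I+\epsilon\dot W$ on $\C^\times$ with $W\psi_a=\psi_a+\epsilon\dot\psi_a$. It respects the frames and satisfies $WA=A_\epsilon W^+$. After transport by $W$, the deformation of a member $\cF$ of a flag is a section of $\Hom(\cF,\cE/\cF)$ with $m-1$ zeros. This bundle is an iterated extension of line bundles of degree $\le2k$. So $W$ respects the flags.

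It remains to show that $W$ is regular at $0$. In the triangular forms of Lemma \ref{lemm:normal}(2), $W$ is block upper triangular and
\[
W^+=U_\epsilon^{-1}(x^{-\mu}Wx^\mu)U.
\]
The right-hand side is a linear operator on such matrices that is holomorphic at $x=0$. Therefore $W$ has polynomial growth and is meromorphic at $0$. If it had a pole of order $i>0$, then $q^{-i}$ would be an eigenvalue of this operator at $x=0$. Its nonzero eigenvalues are quotients of exponents of the same block, so this is excluded.
\end{proof}

\subsection{Charts and slices}
For $\alpha\in\Z^n$, let $\cG_\alpha$ be the affine space of matrices $g$ with $g_{ii}=x^{\alpha_i}$, in which $g_{ij}$ for $i\ne j$ is a combination of the $x^r$ with $\alpha_i<r<\alpha_j$. If $g\in\cG_\alpha$, the slopes bound the degrees of $A^{\pm1}$. So the systems with $g\in\cG_\alpha$ form an explicit affine scheme $\cQ_\alpha$ of finite type over $\Q$. By the Birkhoff--Grothendieck theorem, every system over a field is isomorphic to a point of some $\cQ_\alpha$.

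\begin{defi}
Let $t=(t_1,\dots,t_r)$ and $L\ge1$. Let $\|\cdot\|$ denote the sum of the absolute values of the coefficients of a polynomial. A series $\phi=\sum_{i\ge0}\phi_i(t)q^i\in\Z[t][[q]]$ is \emph{$L$-tame} if $\deg\phi_i$ and $\log\|\phi_i\|$ are at most $\sqrt{L(i+L)}$ for all $i$. It is \emph{tame} if this holds for some $L$.
\end{defi}

A tame series converges for $|q|<1$ and all $t$. A product of $L$ factors from a fixed finite set of tame series is $CL$-tame. For the degrees this is the Cauchy--Schwarz inequality. For the norms it follows from $\sum_i\|\phi_i\|e^{-\eta i}\le e^{C/\eta}$ for $0<\eta\le1$.

\begin{lemm}\label{lemm:tame}
Every point of $\cQ_\alpha$ with transcendental $q$ has an affine open neighborhood, with a closed embedding $(q,t)$ in an affine space, on which $\mon=[\beta(q,t)]$. Here $\beta$ is a computable vector of tame series. It does not vanish at any point of the neighborhood with $0<|q|<1$.
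\end{lemm}

\begin{proof}
We include among the $t_i$ all the finitely many regular functions that occur below. The series $qj(q)$ is tame.

For a break $l$, write $c_l^{-1}x^{-d_l}\bigwedge^lA=\sum_iB_ix^i$. By Lemma \ref{lemm:normal}, $B_0$ is an idempotent of rank one. Shrink the neighborhood so that a column $\xi_0$ generates its image. A Pl\"ucker vector of $\cF^0_l$ is $\sum_j\xi_jx^j$, where
\[
\xi_j=\Bigl(I+\frac{q^j}{1-q^j}B_0\Bigr)\sum_{i\ge1}q^{j-i}B_i\xi_{j-i}.
\]
Here $\xi_j$ has degree $O(j)$ in $t$ and $q$-order at least $j^2/C-C$. It is a sum of at most $C^j$ terms, each with denominator dividing $(1-q)\cdots(1-q^j)$. So the values at the marked points are tame.

Multiplication by $\theta^k$, where $\theta=(x;q)_\infty(q/x;q)_\infty$, identifies $\mathsf H$ with the holomorphic kernel of $1-\mathsf T$, where $\mathsf T\varphi=(-x)^kA\varphi^+$. Let $S$ be the coordinate ring. For large $N$, put $\cL_+=x^NS[x]^n$ and $\cL_-=x^{-N}gS[x^{-1}]^n$. Then $\mathsf T$ raises the order at $0$, and $\mathsf T^{-1}$ raises the order at $\infty$. So $1-\mathsf T$ induces a map
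\[
S[x^{\pm1}]^n/(\cL_+\oplus\cL_-)\longrightarrow S[x^{\pm1}]^n/(\cL_+\oplus\mathsf T\cL_-).
\]
Both sides are $H^1$ of very negative bundles on $\PP^1$, so they are locally free of finite rank.

For $0<|q|<1$, the series $\sum_i\mathsf T^{\pm i}$ converge on the analytic completions of $\cL_\pm$. Hence the displayed map has kernel $\mathsf H$ and cokernel $H^1(\cE(k))=0$. It is therefore surjective wherever $q$ is transcendental, and its kernel is free on a neighborhood. Let $\varphi$ represent a basis vector, with $(1-\mathsf T)\varphi=r_++\mathsf Tr_-$ and $r_\pm\in\cL_\pm$. The corresponding solution is
\[
\varphi-\sum_{i\ge0}\mathsf T^ir_++\sum_{i\ge0}\mathsf T^{-i}r_-.
\]
The $i$th terms have degree $O(i)$ in $t$, norm at most $C^{i+1}$, and a factor $q^{i(i-1)/2}$. So the values at the marked points are tame. So are the series $1/\theta(\zeta^i)$, once we reduce by $\zeta^m=1$. Taking minors and products gives $\beta$.
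\end{proof}

A \emph{chart} is an affine open subset of a linear section of such a neighborhood. A \emph{slice} is a chart in which no nonzero tangent vector is a trivial deformation. In a \emph{holomorphic family} of systems we allow the bundle on $\PP^1$ to be given by any holomorphic cocycle.

\begin{lemm}\label{lemm:slice}
Let $p$ be a complex system with transcendental $q$. There is a slice $\cP$ such that every holomorphic family through $p$, parametrized by a polydisc, is isomorphic near $p$ to a holomorphic map into $\cP$.
\end{lemm}

\begin{proof}
We may assume that $g=x^\alpha$. Let $h_0$ and $h_\infty$ be invertible matrices, given by absolutely convergent power series on $|x|\le1$ and on $|x|\ge1$ respectively. Consider the map $(h_0,g,h_\infty)\mapsto h_0gh_\infty$ with $g\in\cG_\alpha$. Comparing Laurent coefficients shows that its differential at $(I,x^\alpha,I)$ is surjective, with kernel of finite dimension $e$.

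By the implicit function theorem, the nearby presentations in $\cQ_\alpha$ of any nearby system are parametrized by an $e$-dimensional manifold that depends holomorphically on the system. This parametrization is an immersion. Indeed, an infinitesimal automorphism vanishes at $\zeta$, hence on $q^\Z\zeta$, hence everywhere.

Choose $e$ hyperplanes defined over $\Q(\zeta)$ that meet the manifold of $p$ transversally at a point near $p$. This is possible because $\Q(\zeta)$ is dense in $\C$. They select a presentation holomorphically. At that point, no nonzero tangent vector of the section is a trivial deformation. Infinitesimal isomorphisms have bounded degree, so this says that a certain matrix of regular functions is injective. That is a Zariski open condition.
\end{proof}

\section{Integral $q$-series on algebraic varieties}\label{sect:growth}

A \emph{variety} means a reduced closed subscheme $Z$ of the $(q,t)$-space that is irreducible over $\Q$, and on which $q$ is transcendental. Choose a transcendence basis $(q,s)$ in $\Q[Z]$. Choose a primitive element $\omega\in\Q[Z]$ with monic minimal polynomial $P\in\Z[q,s,T]$ of degree $e$. Let $\delta\in\Z[q,s]$ be a nonzero multiple of $q\operatorname{disc}P$ such that $\delta t_i\in\Z[q,s,\omega]$ for all $i$.

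A tame series $\phi$ defines an element of $\bigoplus_{i<e}\Q(s)((q))\,\omega^i$. Let $\ord_Z\phi$ be its order in $q$. For a vector of series we take the least order. For a given integer $H$, the inequality $\ord_Z\phi\ge H$ can be checked by a finite computation.

A \emph{ball} is a relatively compact coordinate ball in the smooth part of $Z^<$. Whenever we speak of computability, coordinates are algebraic (or $\sigma$, where $q=\e(\sigma)$), and centers and radii are rational.

\begin{prop}\label{prop:growth}
For each ball $B$ there is a computable $C$ such that the following hold for every $L$-tame $\phi$ and every $H\ge CL$.
\begin{enumerate}
\item If $\ord_Z\phi\ge H$, then $\sup_B|\phi|\,|q|^{-H}\le e^{C\sqrt{HL}}$.
\item If $\ord_Z\phi\le H$, then $\sup_B|\phi|\,|q|^{-H}\ge e^{-C\sqrt{HL}}$.
\end{enumerate}
In particular, if $\phi$ vanishes on a nonempty open subset of $Z^<$, then $\ord_Z\phi=\infty$ and $\phi$ vanishes on all of $Z^<$.
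\end{prop}

Since $Z^<$ may be disconnected, (2) needs an arithmetic argument. It is a quantitative form of Fatou's proof that an algebraic integer power series converging in the unit disc is rational.

\begin{lemm}\label{lemm:fatou}
Let $h\ge1$, and let $G\in\Z[q,s,T]$ satisfy $\deg_TG<e$, $G|_{q=0}\ne0$, $\deg_sG\le h$ and $\log\|G\|\le h$. Then $\sup_B|G(q,s,\omega)|\ge e^{-Ch}$, where $C$ is computable from $Z$ and $B$.
\end{lemm}

\begin{proof}
The part of $Z^<$ where $\delta\ne0$ is a finite covering of the connected manifold $\{|q|<1,\ \delta\ne0\}$. Fix a small ball of values of $s$ over which the roots $\omega_i$ of $P$ are convergent Puiseux series in $q$. Every component of the covering contains one of these branches. Put $G_i=G(q,s,\omega_i)$, and number the branches so that the orders satisfy $0\le\lambda_1\le\dots\le\lambda_e<\infty$. The Vandermonde matrix gives $\lambda_1\le C$.

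We have $|G|\le e^{Ch}$ where $|q|\le1$ and $s$ is bounded. The Schwarz lemma, Cauchy's estimate and (A2) give two facts.
\begin{enumerate}
\item[(a)] $|G|\le e^{Ch-\lambda_i/C}$ on any fixed ball of the component that contains the $i$th branch.
\item[(b)] Let $E\in\Z[q,s]$ have $q$-order $\lambda<\infty$, with $\deg_sE$ and $\log\|E\|$ at most $Ch$. Then $\sup|E|\ge e^{-C(h+\lambda)}$ on any fixed ball.
\end{enumerate}

We claim that $\lambda_{j+1}\le C(\lambda_j+h)$. Suppose that $\Lambda=\lambda_{j+1}$ is much larger than $\lambda_j+h$. The $j$th elementary symmetric function $E$ of the $G_i$ lies in $\Z[q,s]$ and is congruent to $G_1\cdots G_j$ modulo $q^\Lambda$. So its order is at most $e\lambda_j$. If one component contained branches $i\le j$ and $i'>j$, then by (a) every term of $E$ would be at most $e^{Ch-\Lambda/C}$ on a fixed ball. This contradicts (b).

Hence the coefficients of $P_1=\prod_{i\le j}(T-\omega_i)$ are holomorphic for $|q|<1$ and all $s$, and they are bounded by $C(1+|s|)^C$. They lie in $\Q(s)[[q]]$, since the Galois group of $\Q(s)((q))$ preserves orders. So they lie in $\Q[s][[q]]$ and have bounded degree in $s$. By Parseval's formula, the sum of the squares of their Taylor coefficients is at most $C$. If all these coefficients were integers, $P_1$ would be a proper polynomial factor of $P$.

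Therefore, subtracting an integer polynomial from a coefficient of $P_1$, we get a series $\alpha$ whose leading coefficient $\alpha_0(s)$ is not in $\Z[s]$. It is integral over $\Z[q,s]$, of some degree $e'$. It depends only on the set of branches.

The coefficient of $y^{e-j}$ in $\prod_i(y+G_i\cdot(T-\omega_i))$ lies in $\Z[q,s,T]$ and is congruent to $EP_1$ modulo $q^\Lambda$. So $E\alpha$ has integer coefficients modulo $q^\Lambda$. By the integrality of $\alpha$, so has $E^{e'}\alpha^r$ for every $r\ge0$. Take $r=\lfloor\Lambda/C\rfloor$, so that its order is less than $\Lambda$. If $E_0$ is the leading coefficient of $E$, then $E_0^{e'}\alpha_0^r\in\Z[s]$. By Gauss's lemma, $\|E_0\|\ge2^{r/e'}$. Thus $\Lambda\le Ch$, which proves the claim.

It follows that $\prod_iG_i\in\Z[q,s]$ has order at most $Ch$. Now (b) proves the lemma. For computability, expand $P_1$ for each of the finitely many proper nonempty sets of branches. After finitely many terms, one finds either a coefficient outside $\Z[s]$ or a violation of the bounds above.
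\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
Write $\delta=q^\iota\delta_1$ with $q\nmid\delta_1$. Let $\phi^*$ be the truncation of $\phi$ after $q^{2H}$. If $H\ge CL$, then $\phi-\phi^*$ has order greater than $H$ on $Z$, and it is at most $|q|^{2H}e^{C\sqrt{HL}}$ on $B$. For $D=\lceil\sqrt{L(2H+L)}\rceil$ we have
\begin{equation}\label{eq:trunc}
\delta^D\phi^*\in\Z[q,s,\omega],
\end{equation}
with $s$-degree and logarithmic norm $O(\sqrt{HL})$.

If $\ord_Z\phi\ge H$, then $\delta_1^D\phi^*$ is $q^H$ times a polynomial with these bounds. This gives (1) away from $\delta=0$, and then on every ball by the maximum principle. If $\ord_Z\phi=H_0\le H$, we apply Lemma \ref{lemm:fatou} to $q^{-H_0}\delta_1^D\phi^*$ and get (2).
\end{proof}

The next lemma expresses the fact that a high power of $q$ is far from being modular. Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\Z)$. Put $y=\im\sigma$ and $y'=\im\gamma\sigma$, so that $y/y'=|c\sigma+d|^2$.

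\begin{lemm}\label{lemm:twoballs}
Let $B_1,B_2\subset Z^<$ be balls on which $q=\e(\sigma)$, and suppose that $\sup_{B_1}y/y'<\inf_{B_2}y/y'$. Let $\rho$ map a neighborhood of each $\overline{B_i}$ biholomorphically onto an open subset of $Z'^<$, with $q\circ\rho=\e(\gamma\sigma)$. Let $\eta>2\pi\sup\max(y,y')$. Then there is a computable $C$ with the following property.

Let $\phi,\phi'$ be vectors of $L$-tame series with $N=\min(\ord_Z\phi,\ord_{Z'}\phi')<\infty$. Suppose that, for a scalar function $\lambda$,
\[
|\phi-\lambda\cdot\phi'\circ\rho|\le e^{L-\eta N},\qquad e^{-L}\le|\lambda|\le e^L\qquad\text{on }B_1\cup B_2.
\]
Then $N\le CL$.
\end{lemm}

\begin{proof}
Suppose that $N/L$ is large. Let $N=\ord_Z\phi$, the other case being symmetric. Choose $\xi$ strictly between $\sup_{B_1}y/y'$ and $\inf_{B_2}y/y'$. We apply Proposition \ref{prop:growth} and omit factors $e^{O(\sqrt{NL})}$.

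If $\ord_{Z'}\phi'\ge\xi N$, then $|\phi'\circ\rho|\le e^{-2\pi\xi Ny'}$ on $B_1$, while $|\phi|\ge e^{-2\pi Ny}$ somewhere on $B_1$. If $\ord_{Z'}\phi'\le\xi N$, then $|\phi'\circ\rho|\ge e^{-2\pi\xi Ny'}$ somewhere on $B_2$, while $|\phi|\le e^{-2\pi Ny}$ on $B_2$. Both cases contradict the hypothesis.
\end{proof}

\section{The modular transform}\label{sect:modular}

\subsection{Statement}
Let $\gamma\equiv I\pmod m$ and $c>0$. Put
\[
\hbar=c\sigma+d,\qquad z=1/\hbar,\qquad\tau=\gamma\sigma=(a-z)/c,\qquad\tilde q=\e(\tau).
\]
A \emph{sector} is a set $\Sec=\{|z|>R_0,\ |\arg z|<\pi/2+\ep_0\}$ with $\ep_0>0$ small. Let $\cM(\Sec)$ be the quotient field of the ring of holomorphic functions on $\Sec$ that are $e^{O(|z|)}$.

\begin{prop}\label{prop:modular}
Let $p(\sigma,s)$ be a holomorphic family of systems with $q=\e(\sigma)$, defined near $(-d/c,0)$. Then there are a sector $\Sec$ and a holomorphic family of systems $\tilde p(\sigma,s)$ with parameter $\tilde q$, defined for $z\in\Sec$ and small $s$, such that the following hold.
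\begin{enumerate}
\item If $\im\sigma>0$, then $\mon(\tilde p)=\mon(p)$, and $\tilde p$ is non-resonant if $p$ is.
\item For fixed $s$, the system $\tilde p$ is isomorphic, outside a discrete set of $z$, to a point of a chart with coordinates in $\cM(\Sec)$.
\end{enumerate}
\end{prop}

Let $A^{(i)}$ be the matrix for which $\psi=A\psi^+$ implies $\psi(x)=A^{(i)}(x)\psi(q^ix)$. Put $x=\e(\hbar u)$ and $X=\e(u)$. The numbers $\hbar$ and $\hbar\tau$ generate $\Z+\Z\sigma$. So a solution of $\psi=A\psi^+$ is the same as a function of $u$ that satisfies the two commuting equations
\begin{align}
\psi(u)&=A^{(c)}(x)\psi(u+1),\label{eq:short}\\
\psi(u)&=A^{(a)}(x)\psi(u+\tau).\label{eq:long}
\end{align}
The local solutions of \eqref{eq:short} will form a vector bundle on the $X$-sphere. On it, \eqref{eq:long} is a $\tilde q$-difference equation.

If $\zeta=\e(w)$, then at $u=iw$ we have $X=\zeta^i$ and $x=q^{ciw}\zeta^i$, with $ciw\in\Z$. There we use the frame $V_iA^{(ciw)}(\zeta^i)$. For $\im\sigma>0$ the two systems then have the same elliptic curve, the same meromorphic solutions and the same framed values. It remains to construct the bundle, including its ends, and to identify the flags.

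\subsection{Local solutions}
Let $\Lambda$ be a matrix and $\im\varpi>0$. The \emph{rates} of $\Lambda$ are the numbers $-\re(\varpi\lambda)/\im\varpi$, where $\lambda$ is an eigenvalue. Adding $2\pi i$ to $\lambda$ adds $2\pi$ to the rate. So every invertible matrix has a logarithm whose rates lie in an open interval $(\rho_-,\rho_+)$ of length less than $2\pi$.

\begin{lemm}\label{lemm:local}
For such $\Lambda,\varpi,\rho_\pm$ there is $\ep>0$ with the following property. Let $J$ be holomorphic near the strip
\[
u=u_0+t+\varpi y,\qquad0\le t\le1,\quad0\le y<y_1\le\infty,
\]
with $|J-e^\Lambda|\le\ep$. Then $\Phi(u)=J(u)\Phi(u+1)$ has an invertible holomorphic solution for $0<y<y_1$, which satisfies
\[
|\Phi|\le Ce^{\rho_+\im(u-u_0)},\qquad|\Phi^{-1}|\le Ce^{-\rho_-\im(u-u_0)}
\]
on the strip. If $\Lambda=0$ and $|J-I|\le\ep|\e(u-u_0)|^{r+1/2}$ with $r\in\Z_{\ge0}$, then there is a solution $I+O(\ep|\e(u-u_0)|^{r+1/2})$. The solutions depend holomorphically on $J$, $u_0$ and $\varpi$. The constants are locally uniform in $\Lambda$ and $\varpi$, and are independent of $y_1$.
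\end{lemm}

\begin{proof}
The Cauchy--Riemann operator is $\bar D=\partial_y-\varpi\partial_t$. Let $\chi(t)$ be smooth, equal to $1$ near $0$ and to $0$ near $1$. Put
\[
\Phi=\bigl(I+\chi(t)(Je^{-\Lambda}-I)\bigr)e^{-t\Lambda}\varphi .
\]
The requirements become that $\varphi$ is periodic in $t$ and that $(\bar D+\varpi\Lambda)\varphi=\alpha\varphi$, where $\alpha=O(\ep)$. Extend $\alpha$ by zero to the whole cylinder.

The operator $\bar D+\varpi\Lambda$ has the fundamental solution
\[
e^{-\varpi(y-y')\Lambda}\big/\bigl(1-\e(u-u')\bigr).
\]
This kernel is bounded on the functions that are $O(e^{\rho_+y\im\varpi})$, because every rate $\rho$ satisfies $\rho<\rho_+<\rho+2\pi$. A Neumann series gives $\varphi=e^{-\varpi y\Lambda}+O(\ep e^{\rho_+y\im\varpi})$. In the same way, the adjoint equation has a solution $\varphi^*=e^{\varpi y\Lambda}+O(\ep e^{-\rho_-y\im\varpi})$.

The product $\varphi^*\varphi$ is holomorphic on the cylinder and is $o(e^{2\pi|\im u|})$. So it is a constant $I+O(\ep)$, and this gives the bound for $\Phi^{-1}$. For the second statement, multiply the kernel by $\e(u-u')^{r+1}$. All the kernels are holomorphic in $\varpi$.
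\end{proof}

\subsection{The main construction}
We prove Proposition \ref{prop:modular}(1). We work on a disc $|z-z_0|<\ep_1R$, where $R=|z_0|$ is large. The estimates that involve $R$ are uniform in $z_0$ and $s$. The constants are chosen in the order $\ep_0,M,r,\ep_1,R_0$.

Let $\ell$ be the line $i\hbar^{-1/2}\mathbb R$ in the $u$-plane. On its upper half we have $\log|1/X|\asymp|u|$ and $\log|1/x|\asymp|u|/R$. The function $\mathsf G(u)=\e(-c\hbar u(u-1)/2)$ satisfies $\mathsf G(u)=x^c\mathsf G(u+1)$. Since $\hbar u^2$ is real on $\ell$, we have $\mathsf G^{\pm1}=e^{O(|u|+R)}$ within distance $2R$ of $\ell$.

\emph{Step 1: separating the slopes.} Put $K=\lceil MR\rceil$. Solve \eqref{eq:riccati} in $\C[x]/(x^K)$, with the norm $\sum_i|G_i|r_1^i$. The shift and its inverse have norm at most $\max|q|^{\pm K}\le e^{CM}$ there. So the iterations are contractions once $r_1$ is small in terms of $M$. Each successive slope loses a bounded number of orders in $x$. We obtain truncations $G,U_j$ of the matrices in Lemma \ref{lemm:normal}(1), and $r=r(M)>0$, such that
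\begin{equation}\label{eq:decouple}
G^{-1}AG^+=\bigl(I+O(|x|^{K/2})\bigr)\bigoplus_jx^{\kappa_j}U_j\qquad(|x|\le r).
\end{equation}
Moreover, $G^{\pm1}$ is bounded there, and $U_j-U_j(0)$ is as small as we wish.

\emph{Step 2: a single slope.} Write the $c$-fold iterate of $x^{\kappa_j}U_j$ as $x^{c\kappa_j}J_j$. Fix once and for all a logarithm $\Lambda_j$ of $J_j$ at $x=\hbar=s=0$, and an interval $(\rho_-,\rho_+)$ for the direction $\varpi=i$. If $\ep_0$ is small, this interval serves all directions within $2\ep_0$ of the vertical. One such direction satisfies $\im(\hbar\varpi)\ge\ep_0|\hbar\varpi|/2$.

Apply Lemma \ref{lemm:local} to $J_j$ on a half-strip with that direction, starting near a point of $\ell$ where $|x|=r/2$. Extend the solution $\Phi_j$ horizontally by its equation. In the region above the starting point where $|x|\le r/2$, we get $\Phi_j^{\pm1}=O(e^{C|u|})$, with $C$ independent of $M$.

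We shall use the following comparison.
\begin{enumerate}
\item[$(*)$] Let $\Phi'$ solve the same equation, or the one given by another truncation with $K\ge MR/2$. Suppose that $\Phi'=O(e^{\rho_+\im u})$ on a half-strip with a direction as above. Then $\Phi_j^{-1}\Phi'=o(1/X)$ along $\ell$.
\end{enumerate}
Indeed, passing between the two half-strips costs a factor $O(e^{C\ep_0\im u})$, and $\rho_+-\rho_-+C\ep_0<2\pi$. This gives the estimate on the half-strips. Between them and $\ell$, the matrix $\Phi_j^{-1}\Phi'$ is periodic up to factors $I+O(e^{-|u|})$ if $M$ is large.

\emph{Step 3: the frame at $X=0$.} Substitute
\[
\Psi_0=G\cdot\bigoplus_j\mathsf G^{\kappa_j}\Phi_j\cdot\varphi
\]
in \eqref{eq:short}. By \eqref{eq:decouple}, the equation for $\varphi$ has coefficient $I+O(e^{-(M/C-C)|u|})$. This holds within distance $2R$ of the upper half of $\ell$, for $|u|$ larger than a fixed multiple of $R$. Apply the second part of Lemma \ref{lemm:local} with $\varpi=i(R\hbar)^{-1/2}$. It gives $\varphi=I+O(|X|^{M'})$ along $\ell$, where $M'$ is as large as we wish. The equation extends this estimate, with a smaller $M'$, to distance $2R$ from $\ell$.

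We declare $\Psi_0$ to be a frame at $X=0$. If $\Psi_0'$ comes from other choices, then $\Psi_0^{-1}\Psi_0'$ is periodic. By $(*)$, it and its inverse are $o(1/X)$, hence holomorphic at $X=0$. So the extension of the bundle does not depend on the disc or on the choices. The end $X=\infty$ is treated in the same way.

\emph{Step 4: the middle.} The rest of $\ell$ is a segment of length $O(R)$, on which $x$ stays in a fixed compact subset of $\C^\times$. Cover it by a bounded number of overlapping pieces of length $\asymp R$, on each of which $A^{(c)}$ is nearly constant. Apply Lemma \ref{lemm:local} on each piece. We obtain frames $\Psi_0,\dots,\Psi_l$ on consecutive discs and annuli of the $X$-sphere. There are radii $r_1<\dots<r_l$ with $\log r_j=O(R)$ and $r_{j+1}/r_j\ge e^{R/C}$, such that the transition matrices $T_j=\Psi_j^{-1}\Psi_{j-1}$ satisfy
\begin{equation}\label{eq:cocycle}
|T_j^{\pm1}|\le e^{CR}\qquad\text{for }e^{-R/C}\le|X|/r_j\le e^{R/C}.
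\end{equation}

\emph{Step 5: slopes and flags.} In the frame $\Psi_0$, equation \eqref{eq:long} has the matrix $\tilde A=\Psi_0(u)^{-1}A^{(a)}\Psi_0(u+\tau)$. Since $c\hbar\tau=a\hbar-1$, the function $x^a\mathsf G(u+\tau)/\mathsf G(u)$ is a constant multiple of $X$. Hence
\[
\tilde A=\bigoplus_jX^{\kappa_j}\tilde U_j+O(X^{M''})
\]
with $M''$ large. Here $\tilde U_j$ is a scalar multiple of the periodic matrix $\Phi_j(u)^{-1}U_j^{(a)}\Phi_j(u+\tau)$. By $(*)$, applied in both directions, $\tilde U_j^{\pm1}$ is holomorphic at $X=0$. So $\tilde A$ has slopes $\mu$, and $\tilde p$ is a system.

Let $\im\sigma>0$. By Lemma \ref{lemm:normal}(2), $\cF^0_l$ agrees with the span of the first $l$ columns of $G$ up to $O(|x|^{K/2})$. In the frame $\Psi_0$ it is therefore a holomorphic invariant subbundle that agrees with the coordinate subspace up to $O(X^{M''})$. By \eqref{eq:growth} it belongs to the flag of $\tilde p$. Thus $\mon(\tilde p)=\mon(p)$.

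Finally, let $p$ be non-resonant. By (A1) and $(*)$, we may compute $\tilde U_j(0)$ with $U_j$ constant and $\Phi_j=e^{-u\Lambda}$, where $\Lambda$ is a logarithm of $J_j$ that is a polynomial in $U_j$. Equal exponents then give equal exponents. Exponents with quotient $\e(w)$ give exponents with quotient in $\e(w/\hbar)\tilde q^{\,\Z}$. This lies in $\tilde q^{\,\Z}$ only if $\e(w)\in q^\Z$, and then the original exponents are equal. So $\tilde p$ is non-resonant. \qed

\subsection{Exponential type}
We prove Proposition \ref{prop:modular}(2). Let $\mathsf V_z$ be the space of sections of the bundle with a pole of order $\le k_1$ at $X=0$. It is the kernel of the \v Cech differential
\[
\partial(\varphi_0,\dots,\varphi_l)=(\varphi_j-T_j\varphi_{j-1})_{1\le j\le l}.
\]
We use the norms of absolutely convergent Laurent series on the circles $|X|=r_j$.

We first show that, for some $k_1$ independent of $R$, the map $\partial$ has a right inverse of norm $e^{O(R)}$ that is holomorphic on the disc. Choose even integers $k_1\gg\dots\gg k_l\gg1$. Given $h$ on the $j$th circle, put
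\[
\varphi_{j-1}=-(T_j^{-1}h)_{\ge-k_j},\qquad
\varphi_j=\bigl(T_j\,(T_j^{-1}h)_{<-k_j}\bigr)_{\le-k_j/2},
\]
and let the other $\varphi_i$ be zero. The subscripts select powers of $X$. By \eqref{eq:cocycle}, the error $\partial\varphi-h$ is at most $e^{CR-k_jR/C}\|h\|$ on the circles $j$ and $j+1$. It is at most $e^{Ck_jR}\|h\|$ on the circle $j-1$, and it is zero on the others. Give the circles weights $w_j$ with $w_j/w_{j-1}=4e^{Ck_jR}$. Since $k_j\gg k_{j+1}$, the error operator has weighted norm at most $1/2$. A Neumann series gives the right inverse.

So $H^1=0$. After increasing $k_1$ by one, $\mathsf V_z$ generates the twisted bundle. It has constant dimension $h$, and it is the image of a holomorphic projection of norm $e^{O(R)}$.

An element of $\mathsf V_z$ is an entire solution of \eqref{eq:short}. Restriction embeds $\mathsf V_z$ in the Hilbert space $\mathsf B$ of square integrable holomorphic vectors on $|u|<2$. By \eqref{eq:cocycle}, each component $\varphi_j$ of a section is at most $e^{CR}\|\varphi\|$ on an annulus that is wider by the factor $e^{R/C}$. A bounded number of applications of the three circles theorem gives
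\[
\|\varphi\|\le e^{CR}\|\varphi\|^{1-\vartheta}\|\varphi\|_{\mathsf B}^\vartheta
\]
with a fixed $\vartheta>0$. So the two norms on $\mathsf V_z$ agree up to factors $e^{O(R)}$.

Apply the projection to an orthonormal basis of $\mathsf V_{z_0}$. We get a section of the line bundle $\bigwedge^h\mathsf V_z\subset\bigwedge^h\mathsf B$ on the disc, of norm $e^{O(R)}$ and of norm $1$ at $z_0$. By Lemma \ref{lemm:lift}, on a slightly smaller sector this line bundle has a nonzero section of norm $e^{O(|z|)}$.

Choose $h$ evaluation functionals that are independent for generic $z$, and let $\psi_1,\dots,\psi_h$ be the dual basis of $\mathsf V_z$. By Cramer's rule, every functional that is holomorphic in $z$ and has norm $e^{O(|z|)}$ takes values in $\cM(\Sec)$ on the $\psi_i$. This applies to $\psi(u)$ and to $A^{(a)}\psi(u+\tau)$ for each fixed $u$, and to the framed values.

Number the basis so that $\Psi=(\psi_1,\dots,\psi_n)$ is generically invertible. The entries of $\Psi^{-1}\psi_i$ and of $\Psi^{-1}A^{(a)}\Psi(u+\tau)$ are rational in $X$. They take values in $\cM(\Sec)$ at infinitely many constants $X$, so their coefficients lie in $\cM(\Sec)$. Thus the bundle, the equation and the frames are defined over this field. Since $\tilde q$ is transcendental, the Birkhoff--Grothendieck theorem and Lemma \ref{lemm:tame} give a point of a chart. \qed

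\subsection{Transitions}
The cusps $-d/c$ with $\gamma\equiv I\pmod m$ are dense in $\mathbb R$. So, given a family defined near a real value of $\sigma$, we can apply Proposition \ref{prop:modular} at a nearby cusp. Then we can apply Lemma \ref{lemm:slice} at a real point where $\tilde q$ is transcendental. The result is again a family defined near a real point.

\begin{defi}
A \emph{transition} from a variety $Z$ in a chart to a chart $\cP$ is a holomorphic map $\Omega\colon U\to\cP$ obtained by finitely many such steps. Here $U$ is a coordinate polydisc of $Z$ whose first coordinate $\sigma$ is real at the center.
\end{defi}

Let $U^+$ be the part of $U$ where $\im\sigma>0$. For some $\gamma\in\mathrm{SL}_2(\Z)$, a transition satisfies
\begin{equation}\label{eq:transition}
q\circ\Omega=\e(\gamma\sigma)\ \text{ on }U,\qquad\mon\circ\,\Omega=\mon\ \text{ on }U^+.
\end{equation}

\begin{rema}\label{rema:effective}
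Transitions can be enumerated and evaluated to any precision. The matrices in Steps 1--4 are fixed points of explicit contractions, or sums of Neumann series with explicit kernels. The passage to a slice solves an explicit equation in a Banach space. Its differential is inverted by splitting Laurent series and inverting a finite matrix, so Newton's method applies from any sufficiently good polynomial approximation.

Thus a transition is specified by finitely many rational data. These are the matrices $\gamma$, the branches of the logarithms, the constants and strips above, the charts, and the initial approximations. Its validity is a finite list of strict inequalities between computable numbers. Whenever they hold, \eqref{eq:transition} holds exactly, by the proof above. Every transition of a computable family has such a description after $U$ is shrunk.
\end{rema}

\section{Algebraic families of identities}\label{sect:alg}

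\subsection{Identities pass to the Zariski closure}

\begin{prop}\label{prop:closure}
Let $t\in\cM(\Sec)^r$, and let $Z$ be the Zariski closure over $\Q$ of the curve $(\tilde q,t(z))$. If a tame series $\phi$ vanishes on the part of this curve where $|\tilde q|<1$, then it vanishes on $Z^<$.
\end{prop}

\begin{proof}
Write $q$ for $\tilde q$. Let $W$ be the Zariski closure of the curve over $\C$. It is defined over a finitely generated field $F\subset\C$. By Noether normalization, there are linear forms $s_1,\dots,s_e$ in $t$, algebraically independent over $\C(q)$, such that $t$ is integral over $F(q)[s]$.

For small $q\neq0$, let $\Phi(q,s)$ be the product of the values of $\phi$ on the fiber of $W$ over $(q,s)$, counted with multiplicity. It is holomorphic, it has an expansion in $F[s]((q))$, and it vanishes on the curve. We show that $\Phi=0$.

Let $a_0$ be a common denominator of the $s_i(z)$, of exponential type. On the disc $D_R$ of Lemma \ref{lemm:carlson} we have $\log|1/q|\asymp R$. By that lemma, for all large $R$ we have $|a_0|\ge e^{-CR}$ on at least half of $D_R$. Fix $N$ so that $s'=q^Ns$ satisfies $|s'|\le|q|$ on these sets.

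If $|t|\le|q|^{-C}$ and $q$ is small, tameness gives $|\phi|\le|q|^{-C'}$. So a power of $q$ times $\Phi(q,q^{-N}s')$ is a holomorphic function $\Phi_1(q,s')$ near the origin. Suppose that $\Phi_1\ne0$, and let $\mathfrak m$ be the maximal ideal at the origin. The ideal $(\Phi_1)+\mathfrak m^H$ has codimension $O(H^e)$. The polynomials of degree $\le L$ in $(q,s')$ form a space of dimension $\asymp L^{e+1}$. So for every $M$ there are $L\ge1$ and a nonzero polynomial $P$ of degree $\le L$ in $(\Phi_1)+\mathfrak m^{ML}$.

The holomorphic function $a_0^LP(q,s'(z))$ is $O(e^{CL|z|})$ on $\Sec$, with $C$ independent of $M$. It is $O(e^{CLR-MLR/C})$ on half of $D_R$. For large $M$, Lemma \ref{lemm:carlson} shows that it is zero. This contradicts the algebraic independence of the $s_i$. Hence $\Phi=0$.

Spread $W$ out to a family over a $\Q$-variety with function field $F$. The identity $\Phi=0$ holds in $F[s]((q))$, so it holds on all fibers near $W$. Hence $\phi$ vanishes on a nonempty open set of complex points of the total space. The total space dominates $Z$, so $\phi$ vanishes on a nonempty open subset of $Z^<$. Now apply Proposition \ref{prop:growth}.
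\end{proof}

\begin{coro}\label{coro:closure}
Let $Y$ be a projective algebraic set over $\Q$, and suppose that the family $p$ of Proposition \ref{prop:modular} has monodromy in $Y$. Let $\Omega$ be a local presentation of $\tilde p$ in a slice, and let $Z'$ be the Zariski closure over $\Q$ of its image. Then $\mon(Z'^<)\subseteq Y$.
\end{coro}

\begin{proof}
There are only countably many proper closed subsets of $Z'$ over $\Q$. So, for suitable $s$, all but countably many points of the curve $\Omega(\cdot,s)$ are generic points of $Z'$. By Proposition \ref{prop:modular}(2), one of them, say $p'$, is isomorphic to a point of a curve with coordinates in $\cM(\Sec)$. Let $Z''$ be the Zariski closure of that curve over $\Q$. Proposition \ref{prop:closure}, applied to $P(\beta)$ for the equations $P$ of $Y$, gives $\mon(Z''^<)\subseteq Y$.

Every conjugate of $p'$ under $\operatorname{Aut}(\C)$ is isomorphic to a point of $Z''$. These conjugates are dense in $Z'(\C)$, and the corollary follows by continuity.
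\end{proof}

\subsection{Stable families have algebraic monodromy}

\begin{prop}\label{prop:dimension}
Let $Z,Z'$ be varieties in charts. Suppose that a nonempty open subset of $Z^<$ is mapped biholomorphically onto an open subset of $Z'^<$ by a map that satisfies \eqref{eq:transition} with $c\ne0$. Then the Zariski closure $Y$ of $\mon(Z^<)$ over $\Q$ has dimension at most $\dim Z$.
\end{prop}

\begin{proof}
Suppose that $\dim Y>\dim Z$. Fix a large $M$, and let $L$ be much larger. There are at least $L^{\dim Y}/C$ monomials of degree $L$ that are linearly independent on $Y$. Let $P$ be a linear combination of them. By \eqref{eq:trunc}, the condition $\ord_ZP(\beta)\ge ML$ consists of $O_M(L^{\dim Z})$ linear equations with integer coefficients of size $e^{O_M(L)}$. By (A3) it has a nonzero integer solution with coefficients $O_M(L)$.

Let $\beta'$ be the vector $\beta$ of the chart of $Z'$. Then $\phi=P(\beta)$ and $\phi'=P(\beta')$ are $CL$-tame, with $C$ independent of $M$. On corresponding fixed balls they differ by a factor of modulus $e^{O(L)}$. Since $P$ does not vanish on $Y$, the order of $\phi$ is finite. Proposition \ref{prop:growth} gives $\ord_{Z'}\phi'\ge ML/C$. On the other hand, $|c\sigma+d|$ is not constant, so Lemma \ref{lemm:twoballs} applies. It shows that one of the two orders is at most $CL$. This is a contradiction for large $M$.
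\end{proof}

\begin{theo}\label{theo:family}
Let $\Gamma$ be a one-dimensional variety in a chart whose generic point is non-resonant. Let $Y$ be the Zariski closure of $\mon(\Gamma^<)$ over $\Q$. Then there are varieties $Z,Z'$ in slices, and transitions $\Omega_0$ from $\Gamma$ into $Z$ and $\Omega_1$ from $Z$ into $Z'$, such that
\begin{enumerate}
\item $\mon$ maps $Z^<$ and $Z'^<$ into $Y$, and $\dim Z=\dim Z'=\dim Y$;
\item $\Omega_1$ is a local isomorphism onto an open subset of $Z'$, with $c\neq0$;
\item the values of $\Omega_0$ and $\Omega_1$ at very general points are non-resonant.
\end{enumerate}
\end{theo}

\begin{proof}
By Proposition \ref{prop:growth}, every nonempty open subset of $\Gamma^<$ has Zariski dense image in $Y$, and $Y$ is irreducible over $\Q$. We construct varieties $Z_i$ with $\mon(Z_i^<)\subseteq Y$, together with germs of curves $p_i$ in $Z_i$. Each germ is parametrized by $\sigma$ near a real point, and is non-resonant at its very general points. We start with $Z_0=\Gamma$ and any germ $p_0$.

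Take a resolution of singularities of $Z_i$. After moving the real base point, lift $p_i$ to the resolution. Since $q=\e(\sigma)$ along the lift, there are local coordinates $(\sigma,s)$ in which the lift is given by $s=0$. Apply Proposition \ref{prop:modular} to this family at a nearby cusp. Then apply Lemma \ref{lemm:slice} at a real point with $s=0$. Let $Z_{i+1}$ be the Zariski closure of the image over $\Q$, and let $p_{i+1}$ be the image of $p_i$. Corollary \ref{coro:closure} gives $\mon(Z_{i+1}^<)\subseteq Y$.

Resonance is a countable union of closed conditions over $\Q$, so very general points of $Z_i$ are non-resonant. Hence $\mon$ has generic rank $\dim Z_i$ on $Z_i^<$. This follows from Lemma \ref{lemm:immersion} for $i\ge1$, and from the coordinate $j$ for $i=0$. Therefore $\dim Z_i\le\dim Z_{i+1}\le\dim Y$.

Choose $i\ge1$ with $\dim Z_i=\dim Z_{i+1}$. The map from $Z_i$ to $Z_{i+1}$ is then generically a local isomorphism. The germ $p_i$ has Zariski dense monodromy in $Y$. So Proposition \ref{prop:dimension} gives $\dim Z_i=\dim Y$. Put $Z=Z_i$, and let $\Omega_0$ be the map from $p_0$ to $p_i$.

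For $\Omega_1$, perform one more step at a smooth algebraic point of $Z$ that lies over a suitable cusp and has $dq\ne0$. Let $Z'$ be the closure of the image. As before, $\dim Z\le\dim Z'\le\dim Y$. So $\Omega_1$ is a local isomorphism near a general point with real $\sigma$.
\end{proof}

\section{A proof of the main theorem}\label{sect:proof}

Let $f\in\cR$. Take the system of Proposition \ref{prop:encode}, and let $\Gamma$ be its Zariski closure over $\Q$ in a chart. By Propositions \ref{prop:encode} and \ref{prop:growth},
\begin{equation}\label{eq:goal}
f=0\iff\mon(\Gamma^<)\subseteq\mathcal I.
\end{equation}

\subsection{Certificates}

\begin{defi}
A \emph{candidate} consists of
\begin{itemize}
\item a vector $P$ of homogeneous integer polynomials of the same degree, whose common zeros lie in $\mathcal I$;
\item varieties $Z\subset\cP$ and $Z'\subset\cP'$ in charts;
\item a transition $\Omega_0$ from $\Gamma$ to $\cP$, and a transition $\Omega_1$ from $Z$ to $\cP'$ with $c\ne0$.
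\end{itemize}
We call $Z$ the \emph{target} of $\Omega_0$, and $Z'$ the target of $\Omega_1$. We do not assume that a transition takes values in its target. For each of the two transitions $\Omega$, with domain $U$, we require the following.
\begin{enumerate}
\item[(C1)] $\Omega(U)$ is relatively compact in a product $\Delta_1\times\Delta_2$ of polydiscs in the $(q,t)$-space, where $q$ is a coordinate of $\Delta_1$. In this product the target is the graph of a holomorphic map $\Delta_1\to\Delta_2$. Let $\pi$ be the projection onto the graph along $\Delta_2$. For $\Omega_1$, the map $\pi\Omega_1$ has invertible differential at the center of $U$.
\item[(C2)] Let $\Phi$ consist of $P(\beta)$ and the equations of the chart of the target. There are a point $p\in U^+$ and a constant matrix $E$ such that
\[
|E\,\partial_{\Delta_2}\Phi-I|<1/2
\]
on a compact convex neighborhood of the segment from $\Omega(p)$ to $\pi\Omega(p)$.
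\end{enumerate}
\end{defi}

These requirements are algebraic conditions or strict inequalities between computable numbers. So by Remark \ref{rema:effective} the candidates can be enumerated.

\begin{prop}\label{prop:sound}
From a candidate one can compute $N_0$ with the following property. If $P(\beta)$ has order at least $N_0$ on each of $\Gamma$, $Z$ and $Z'$, then $f=0$.
\end{prop}

\begin{proof}
All the constants below are computable from the candidate. Consider either transition $\Omega$. Write $\phi$ and $\phi'$ for $P(\beta)$ on the source and on the target. Suppose that both have order at least $N$, where $N$ is large.

By Proposition \ref{prop:growth}(1), $\phi$ and $\phi'\circ\pi\Omega$ are $O(e^{-N/C})$ on a small ball around the point $p$ of (C2). By \eqref{eq:transition},
\begin{equation}\label{eq:compare}
\phi=\lambda\cdot\phi'\circ\Omega\qquad\text{on }U^+,
\end{equation}
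where $\lambda$ is a computable holomorphic function without zeros. So $\phi'\circ\Omega$ is $O(e^{-N/C})$ on that ball too. The equations of the chart vanish at both $\Omega$ and $\pi\Omega$. Hence (C2) gives $\Omega-\pi\Omega=O(e^{-N/C})$ on the ball.

Now $\Omega-\pi\Omega$ is holomorphic and bounded on all of $U$, including the real values of $\sigma$. By (A2) there is $\eta>0$ such that
\[
|\Omega-\pi\Omega|\le Ce^{-\eta N}
\]
on the concentric polydisc of half the size. With \eqref{eq:compare}, this gives
\begin{equation}\label{eq:approx}
|\phi-\lambda\cdot\phi'\circ\pi\Omega|\le C_Be^{-\eta N}
\end{equation}
on every ball $B$ in the upper part of that polydisc. The point is that $\eta$ does not depend on $B$.

First take $\Omega=\Omega_1$. Choose two balls near the center of $U$ on which $|c\sigma+d|$ has disjoint closed ranges, and on which $2\pi\max(y,y')<\eta/2$. Suppose that $N=\min(\ord_Z\phi,\ord_{Z'}\phi')$ is finite. Then \eqref{eq:approx} and Lemma \ref{lemm:twoballs}, with $\rho=\pi\Omega_1$, give a computable bound for $N$. We take $N_0$ larger than this bound. Then $N=\infty$, and $P(\beta)$ vanishes on $Z^<$.

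Next take $\Omega=\Omega_0$, and suppose that $N=\ord_\Gamma\phi$ is finite. Now $\phi'\circ\pi\Omega_0=0$. So \eqref{eq:approx} gives $|\phi|\le C_Be^{-\eta N}$ on a ball where $2\pi y<\eta/2$. By Proposition \ref{prop:growth}(2), this again bounds $N$ computably. We take $N_0$ larger than this bound too. Then $P(\beta)$ vanishes on $\Gamma^<$, and $f=0$ by \eqref{eq:goal}.
\end{proof}

A candidate that passes the finite test of Proposition \ref{prop:sound} is called a \emph{certificate}.

\subsection{Every true identity has a certificate}

\begin{prop}\label{prop:complete}
If $f=0$, then there is a certificate.
\end{prop}

\begin{proof}
Let $Y,Z,Z',\Omega_0,\Omega_1$ be as in Theorem \ref{theo:family}. By \eqref{eq:goal}, $Y\subseteq\mathcal I$. Let $P$ be a basis of the ideal of $Y$ in a large degree. Then $P(\beta)$ has infinite order on $\Gamma$, $Z$ and $Z'$. It remains to check (C1) and (C2).

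Let $\Omega$ be either transition. By Proposition \ref{prop:growth}, $\mon(U^+)$ is Zariski dense in $Y$. So, for a very general $p\in U^+$, the point $p'=\Omega(p)$ is non-resonant, has $j'\neq0$, and is mapped to a smooth point of $Y$.

By Lemma \ref{lemm:immersion}, the differential of $\mon$ is injective on the Zariski tangent space of the slice at $p'$. It therefore embeds $\ker d\Phi$ in the tangent space of $Y$. So $\ker d\Phi$ has dimension at most $\dim Y$. It contains the tangent space of the target, and the target has dimension $\dim Y$. Hence the target is smooth at $p'$, with tangent space $\ker d\Phi$.

It follows that the target is also smooth at the image of a general point with real $\sigma$. There $dq\ne0$, by \eqref{eq:transition}. Replacing $U$ by a small polydisc around such a point gives (C1). For a very general $p$ in the new $U^+$, the differential $d\Phi$ at $\Omega(p)=\pi\Omega(p)$ is injective in the directions of $\Delta_2$. This gives (C2).
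\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Run two procedures in parallel. The first computes the coefficients of $f$ and stops when one is nonzero. The second enumerates the candidates, computes $N_0$ for each, and stops when it finds a certificate. If $f\ne0$, then the first procedure stops, and the second does not, by Proposition \ref{prop:sound}. If $f=0$, then the second procedure stops, by Proposition \ref{prop:complete}.
\end{proof}

\appendix

\section{Standard facts and two lemmas on sectors}\label{sect:appe}

\subsection{Standard facts}
Besides the Birkhoff--Grothendieck theorem and resolution of singularities, we used the following.

\begin{enumerate}
\item[(A1)] (See \cite{Sau} and \cite[Chapter 2]{RSZ}.) Let $q$ be an element of an algebraically closed field of characteristic $0$, nonzero and not a root of unity. The slopes of a formal $q$-difference module are those of the Newton polygon of a defining operator. Their multiplicities are additive in exact sequences, and a ramification of order $s$ multiplies them by $s$. A module with integral slopes has a basis in which its matrix is $\bigoplus_jx^{\kappa_j}C_j$, with $C_j$ constant and non-resonant.

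Over $\C$ with $0<|q|<1$, let $U$ be a holomorphic germ with $U(0)$ invertible. Then $U$ is meromorphically equivalent to a constant matrix. If it is non-resonant, it is holomorphically equivalent to $U(0)$.

\item[(A2)] Let $B,B'$ be relatively compact balls or polydiscs in a connected complex manifold $W$. There is $\vartheta>0$ such that every holomorphic $f$ on $W$ satisfies
\[
\sup_{B'}|f|\le(\sup_B|f|)^\vartheta(\sup_W|f|)^{1-\vartheta}.
\]
The three circles theorem computes $\vartheta$ from a finite chain of coordinate balls. Only the supremum over this chain is needed on the right.

\item[(A3)] (Siegel's lemma.) A system of $r$ homogeneous linear equations in $N>r$ unknowns, with integer coefficients bounded by $H\ge1$, has a nonzero integer solution bounded by $(NH)^{r/(N-r)}$.

\item[(A4)] (\cite[Theorem 4.4.4]{Hor}.) If $v\not\equiv-\infty$ is subharmonic on a plane domain, then there is a holomorphic $h\not\equiv0$ with $\int|h|^2e^{-2v}(1+|z|^2)^{-3}<\infty$.
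\end{enumerate}

\subsection{Functions on a sector}
The first lemma is a form of Carlson's theorem. It is the reason why our sectors have opening greater than $\pi$. Put $D_R=\{|z-(1-i)R|<R/2\}$.

\begin{lemm}\label{lemm:carlson}
There is $C_1=C_1(\Sec)$ with the following property. Let $L\ge1$, and let $h=O(e^{L|z|})$ be holomorphic on $\Sec$. If, for arbitrarily large $R$, we have $|h|\le e^{-C_1LR}$ on at least half of the area of $D_R$, then $h=0$.
\end{lemm}

\begin{proof}
We may assume that $|h|\le e^{L|z|}$. Put $\alpha=\pi/(\pi+2\ep_0)<1$ and fix $z_0\in\Sec$. Let $v$ be the harmonic function on $\Sec\cap\{|z|<4R\}$ with boundary values $L|z|$. The part of the boundary where $|z|\ge r$ has harmonic measure $O(r^{-\alpha})$ at $z_0$. So $v(z_0)\le CLR^{1-\alpha}$.

The subharmonic function $\log|h|-v$ is at most $0$, and it is at most $-C_1LR$ on half of $D_R$. By the mean value inequality, it is at most $-C_1LR/C$ on a smaller concentric disc of radius $\asymp R$. That disc has harmonic measure at least $R^{-\alpha}/C$ at $z_0$. Hence $\log|h(z_0)|\le(C-C_1/C)LR^{1-\alpha}$. This tends to $-\infty$ if $C_1$ is large, uniformly for $z_0$ in a fixed disc.
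\end{proof}

\begin{lemm}\label{lemm:lift}
Let $\mathsf B$ be a Hilbert space, and let $\cL\subset\Sec\times\mathsf B$ be a holomorphic line bundle. Suppose that on every disc $|z-z_0|<\ep|z_0|$ in $\Sec$ it has a section of norm at most $e^{C|z_0|}$, whose norm at $z_0$ is $1$. If $\ep$ is small compared with $\ep_0$, then on a smaller sector $\cL$ has a nonzero section of norm $e^{O(|z|)}$.
\end{lemm}

\begin{proof}
Let $\xi$ be a holomorphic section without zeros, and let $\mathsf m=\Delta\log\|\xi\|$. This is a positive measure. By Jensen's formula, it has mass $O(|z_0|)$ on the concentric disc $\frac14D$ of each of the given discs $D$.

Cover a smaller sector by discs $\frac14D_j$ such that the $D_j$ have bounded overlap. Let $G_j\le0$ be the Green potential in $D_j$ of the restriction of $\mathsf m$ to $\frac14D_j$. Let $\chi_j\ge0$ be a standard cutoff supported in $D_j$ and equal to $1$ on $\frac12D_j$. Where $\chi_j$ varies, $G_j$ is harmonic, of size $O(|z|)$, with gradient $O(1)$. Since $\Delta|z|=1/|z|$, the function $v=\sum_j\chi_jG_j+C|z|$ satisfies $\Delta v\ge\mathsf m$ for large $C$. Also $v\le C|z|$.

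Apply (A4) to the subharmonic function $v-\log\|\xi\|$. We get $h\not\equiv0$ with $\int\|h\xi\|^2e^{-C|z|}<\infty$. The mean value inequality gives $\|h\xi\|=e^{O(|z|)}$ on a slightly smaller sector.
\end{proof}

\end{document}
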